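\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\jm}{j_{\max}}
\newcommand{\ud}{\overline\rho}

\title[Stationary measures of ASEP in half-space]{Stationary Measures and Universal Phase Diagram of ASEP in Half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the asymmetric simple exclusion process in half-space when the dynamics near the origin is a general finite-state Markov mechanism, with no assumption of integrability, reversibility or monotonicity. We show that the mechanism enters the phase diagram through one number, an effective density. This number determines the stationary currents, the long-time current from every initial condition with a density, and the low density, high density and maximal current phases on a long segment. We classify all stationary measures for the usual open ASEP, and for TASEP with any irreducible mechanism. In the remaining cases the classification holds away from a single density.
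\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The bulk state of the asymmetric simple exclusion process (ASEP) is selected by its boundaries. Liggett \cite{Lig75} found the resulting phase diagram for the half-line and the segment in contact with reservoirs. The stationary state on the segment was later computed exactly \cite{DEHP93,SD93}.

Much is now known about the half-space model with a reservoir. Its transition probabilities without absorption, and their Pfaffian form in the totally asymmetric case (TASEP), are obtained by de Gier, Mead, Remenik and Wheeler \cite{dGMRW25}. Fluctuations of the boundary current are determined in \cite{BBCW18,He24}, and KPZ scaling limits of TASEP are constructed in \cite{Zha24,DZ26}. Families of stationary measures appear in \cite{Lig75,Gro04}, and multi-species versions in \cite{BT26}.

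Two basic questions lie behind these results. The first is whether the known stationary measures are all of them. On the full line this was settled in \cite{Lig76}. For half-space geometric last passage percolation it was recently settled by Das, Sorensen and Yang \cite{DSY26}. We know of no such result for half-space ASEP.

The second question is whether the phase diagram depends on the special form of a reservoir. The theory of boundary-induced phase transitions \cite{Kru91,PS99,HKPS01} postulates that a general boundary acts as a reservoir of some effective density. The closest rigorous results use attractiveness. Bahadoran \cite{Bah12} proves hydrodynamic and hydrostatic limits for attractive systems with reservoir-type boundaries. Sonigo \cite{Son09}, following \cite{Gro04}, proves a law of large numbers for TASEP with certain attractive injection rules that depend on the configuration near the origin. General local rates are treated under weakly asymmetric scaling in \cite{Yan25}. Without attractiveness a boundary can react to the congestion that it creates, and so might sustain several different phases. With two species of particles such behaviour is observed in the bridge model \cite{EFGM95}.

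In this paper we address both questions for general local boundary dynamics.

\subsection{Main results}
Particles on $\mathbb N=\{1,2,\dots\}$ jump right at rate $1$ and left at rate $q\in[0,1)$, subject to exclusion. A \emph{boundary mechanism} consists of a finite set $S$ and a Markov generator $B$ on $S\times\{0,1\}$. It acts on the \emph{boundary state} $(s,\eta(1))$, where $s\in S$ is an internal variable and $\eta(1)$ is the occupation of the first site. Our only standing assumption is
\begin{equation}\label{eq:A}
\text{there is a state $(s_*,1)$ which $B$ can reach from every state.}
\end{equation}

Arbitrary Markov dynamics on the first $\ell$ sites are of this form: rename site $\ell$ as site $1$, and let $s$ record the sites before it. Then \eqref{eq:A} holds whenever these sites are able to fill up. This covers injection with feedback, injection in groups, gates with memory, and defects near the entrance. When $S$ is a single point we have a \emph{reservoir}, which injects at rate $\alpha>0$ and absorbs at rate $\gamma\geq0$. This is the model of \cite{dGMRW25}.

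Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and put
\[j(\rho)=(1-q)\rho(1-\rho),\qquad \jm=j(1/2).\]
We say that a stationary measure \emph{has density $\rho$} if the average of its first $n$ spatial shifts converges to $\nu_\rho$ as $n\to\infty$. Our first main result describes the stationary measures.

\begin{thm}[Theorems \ref{thm:class} and \ref{thm:tasep} in the main text]\label{thm:1}
For every $q\in[0,1)$ and every boundary mechanism there is a number $\rho_*\in(0,1/2]$ with the following properties.
\begin{enumerate}
\item[(i)] Every extremal stationary measure has a density $\rho\in\{\rho_*\}\cup[1-\rho_*,1]$, and its current is $j(\rho)$.
\item[(ii)] For each $\rho\in\{\rho_*\}\cup(1-\rho_*,1]$ there is an extremal stationary measure $\pi_\rho$ of density $\rho$. It is unique if $\rho\neq1/2$.
\item[(iii)] Suppose that the mechanism is a reservoir, or that $q=0$ and $B$ is irreducible. Then every $\pi_\rho$ in \textup{(ii)} is unique, and there are no other extremal stationary measures.
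\end{enumerate}
\end{thm}

In case (iii), therefore, the current is a bijection from the extremal stationary measures onto $[0,j(\rho_*)]$. Irreducibility holds, for instance, when particles are created and destroyed on the first $\ell$ sites at positive rates which depend in any way on these sites.

Our second main result identifies the measure selected by a deterministic initial condition. Let $J_t$ be the net number of particles created at site $1$ up to time $t$, and let
\[\cE_t=\frac1t\int_0^t\delta_{(s_u,\eta_u)}\,du,\qquad n_x(\eta)=\sum_{y=1}^x\eta(y).\]

\begin{thm}[Theorem \ref{thm:class} in the main text]\label{thm:2}
Suppose that $n_x(\eta_0)/x\to\rho$. Put $\hat\rho=\rho$ if $\rho>1-\rho_*$, and $\hat\rho=\rho_*$ otherwise. Then $J_t/t\to j(\hat\rho)$ in probability. If $\rho\vee\frac12\neq1-\rho_*$, or if the hypothesis of Theorem \ref{thm:1}\textup{(iii)} holds, then also $\cE_t\to\pi_{\hat\rho}$ in probability. For $\rho\leq1/2$ these limits hold almost surely.
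\end{thm}

In particular, from the empty state the number of particles grows at the deterministic rate $j(\rho_*)$, whatever the mechanism.

Our third main result concerns the segment $\{1,\dots,L\}$. We attach a mechanism $B$ to $\eta(1)$ and a mechanism $B'$ to $1-\eta(L)$, both satisfying \eqref{eq:A}. Let $\rho_*$ and $\rho_*'$ be the numbers given by Theorem \ref{thm:1}.

\begin{thm}[Proved in Section \ref{sec:segment}]\label{thm:3}
For any sequence of stationary measures on the segment, the current converges to $\min\{j(\rho_*),j(\rho_*')\}$ as $L\to\infty$. The law of the configuration seen from a uniformly chosen site converges to
\[\nu_{\rho_*}\ \text{ if }\rho_*<\rho_*',\qquad \nu_{1-\rho_*'}\ \text{ if }\rho_*'<\rho_*,\qquad \nu_{1/2}\ \text{ if }\rho_*=\rho_*'=1/2.\]
\end{thm}

\begin{remark}
Outside the hypothesis of Theorem \ref{thm:1}(iii) our classification is incomplete at one density, namely $1-\rho_*$. If $\rho_*<1/2$ we show that there is at most one extremal measure of this density, and we expect none. If $\rho_*=1/2$ we show that there is at least one, and we expect exactly one. This does not affect the limit of $J_t/t$ or Theorem \ref{thm:3}.
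\end{remark}

Two copies of the process cannot in general be kept ordered. Each copy, however, lies below the process whose first site is always occupied, and we study the second class particles between the two. If there are boundedly many, two copies can be coupled exactly. If they accumulate, they shield the mechanism from everything behind them.

Several of the tools are classical. The count of sign changes in Section \ref{sec:res} is adapted from \cite{Lig76}. The comparison of labelled second class particles with a blocking measure comes from \cite{FKS91,BS09}. Section \ref{sec:tasep} uses the monotone construction of Loynes \cite{Loy62}.

\section{Half-space ASEP}

\subsection{Model outline}
A height function is a map $h:\{0,1,\dots\}\to\mathbb Z$ with $h(x-1)-h(x)=\eta(x)\in\{0,1\}$. Bond $x\geq1$ joins sites $x$ and $x+1$. It carries independent Poisson clocks of rates $1$ and $q$, whose rings act respectively by
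\begin{equation}\label{eq:update}
h(x)\mapsto\min\{h(x-1),h(x+1)+1\},\qquad h(x)\mapsto\max\{h(x-1)-1,h(x+1)\}.
\end{equation}
A \emph{solution} is a trajectory of height functions which follows \eqref{eq:update} at all bonds $x\geq1$, while $h(0)$ makes arbitrary admissible changes, finitely many in finite time. Our process is the solution in which these changes are made by $B$, using one further independent clock for each transition of $B$. Thus $J_t=h_t(0)-h_0(0)$. Unless stated otherwise, all solutions use the same bulk clocks.

In any finite time interval infinitely many bonds do not ring. The following comparisons can therefore be checked one ring at a time.
\begin{enumerate}
\item[(C1)] If $\eta_0\leq\eta_0'$, and $\eta_u(1)\leq\eta_u'(1)$ for $u\leq t$, then $\eta_t\leq\eta_t'$.
\item[(C2)] If $h_0\leq h_0'$, and $h_u(0)\leq h_u'(0)$ for $u\leq t$, then $h_t\leq h_t'$.
\end{enumerate}
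A solution $\bar h$ is \emph{saturated} if site $1$ is refilled immediately, so that $\bar h(0)=\bar h(1)+1$. Each of the inequalities $\eta\leq\bar\eta$ and $h\leq\bar h$ is then preserved, for every solution $h$. The \emph{saturation} of $h$ is the saturated solution with $\bar h_0(x)=h_0(x)$ for $x\geq1$. For it,
\begin{equation}\label{eq:D}
D_t:=\bar h_t(0)-h_t(0)=\#\{x:\bar\eta_t(x)\neq\eta_t(x)\}.
\end{equation}
A site at which two configurations differ is called a \emph{discrepancy}.

\subsection{Preliminaries}
We use two theorems of Liggett on ASEP on $\mathbb Z$; see \cite{Lig76} and \cite[Section VIII.3]{Lig85}.
\begin{enumerate}
\item[(L1)] Every translation invariant stationary measure is a mixture of the $\nu_\rho$.
\item[(L2)] Every translation invariant stationary measure for two copies with common clocks is supported on pairs with $\eta\leq\zeta$ or $\eta\geq\zeta$.
\end{enumerate}
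By strict concavity, a measure as in (L1) with mean density $m$ has mean current in $[0,j(m)]$, and the value $j(m)$ is attained only by $\nu_m$.

For a measure $\mu$ on half-space states, put
\[\cJ(\mu)=\EE_\mu\big[\eta(1)(1-\eta(2))-q\,\eta(2)(1-\eta(1))\big].\]
If $\mu$ is stationary, this is the mean current through every bond. Limit points of the averaged shifts of $\mu$ then fall under (L1), so $0\leq\cJ(\mu)\leq\jm$.

The martingale associated with a local function is almost surely $o(t)$, and so is the compensated current through a bond. Hence, from any initial state, almost surely
\begin{equation}\label{eq:emp}
\text{all limit points of $\cE_t$ are stationary, and }\ J_t/t-\cJ(\cE_t)\to0.
\end{equation}
The same holds for coupled processes.

Every stationary measure is a mixture of extremal ones. If $\mu$ is extremal, the stationary process is ergodic, so $\cE_t\to\mu$ almost surely. The upper density $\ud=\limsup_x n_x(\eta)/x$ is conserved by the dynamics, and so is constant $\mu$-almost surely.

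\subsection{Reservoirs}\label{sec:res}
For a reservoir we use a clock of rate $\alpha$ which fills site $1$ and a clock of rate $\gamma$ which empties it.

\begin{prop}\label{prop:res}
Let $\mu,\mu'$ be extremal stationary measures for a reservoir. If $\cJ(\mu)\geq\cJ(\m\mu')$, then $\mu\leq\mu'$ stochastically. In particular, an extremal stationary measure is determined by its current.
\end{prop}

\begin{proof}
Take a stationary coupling $(\eta,\zeta)$ with common clocks. We first observe that the leftmost discrepancy, at $x$ say, can be brought to site $1$ with positive probability. This is done by injections and right jumps inside $[1,x]$, which leave the sites beyond $x$ unchanged.

Let $\kappa_n$ be the number of sign changes of $\eta-\zeta$ on $[1,n]$, ignoring zeros. A reservoir ring or a ring at a bond $x<n$ does not increase $\kappa_n$. A ring at bond $n$ increases it by at most $\kappa_{n+1}-\kappa_n$. By (L2), discrepancies of opposite signs within a fixed distance of each other have density zero. Hence $\EE\kappa_n=o(n)$.

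Let $E_k$ be the event that site $1$ is a discrepancy, and that the next discrepancy lies in $[2,k]$ and has the opposite sign. On $E_k$ an $\alpha$-ring lowers $\kappa_n$ for all $n\geq k$. Stationarity gives
\[\alpha\PP(E_k)\leq(1+q)\liminf_n\EE[\kappa_{n+1}-\kappa_n]=0.\]
Any unordered pair can reach some $E_k$, by the initial observation. So the pair is almost surely ordered.

Since $\cJ(\mu)=\alpha-(\alpha+\gamma)\EE\eta(1)$, the time average of $\eta(1)-\zeta(1)$ is almost surely a nonpositive constant. On the invariant event $\{\eta\geq\zeta\}$ there is thus almost surely no discrepancy at site $1$. By the initial observation there is then none at all.
\end{proof}

Direct substitution shows that $\nu_r$, $0<r\leq1$, is stationary when
\begin{equation}\label{eq:bern}
\alpha(1-r)-\gamma r=j(r).
\end{equation}
By the spatial law of large numbers all its extremal components have current $j(r)$, so it is extremal. We write $\xi^r$ for the stationary process with law $\nu_r$ and rates $(\alpha,\gamma)=(r,q(1-r))$. Its height function is $g^r$, with $g^r_0(0)=0$.

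\subsection{The saturated process}
On the sites $x\geq2$ a saturated solution is an ASEP with reservoir $(\alpha,\gamma)=(1,0)$, so Proposition \ref{prop:res} applies to it.

\begin{prop}\label{prop:sat}
The saturated process has exactly one extremal stationary measure $\bar\pi_r$ with current $j(r)$ for each $r\in[1/2,1]$, and $\bar\pi_r$ increases with $r$. Moreover:
\begin{enumerate}
\item[(a)] If $\ud(\bar\eta_0)\leq1/2$, then $\bar J_t/t\to\jm$ and $\bar\cE_t\to\bar\pi_{1/2}$ almost surely.
\item[(b)] If $n_x(\bar\eta_0)/x\to\rho>1/2$, then $\bar J_t/t\to j(\rho)$ almost surely, and $\bar\cE_t\to\bar\pi_\rho$ in probability.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r\geq1/2$, and let $\bar\xi^r$ be the saturation of $\xi^r$, with height $\bar g^r$. Consider an extremal component of a limit point of their joint empirical measure. Its first marginal is $\nu_r$, and its second marginal dominates $\nu_r$. The mixtures obtained from the second marginal by (L1) therefore involve only densities at least $r$, so its current is at most $j(r)$. Since $\bar g^r\geq g^r$, \eqref{eq:emp} forces equality for almost every component.

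With Proposition \ref{prop:res} this proves the first assertion. It also shows that, almost surely, $\bar g^r_t(0)/t\to j(r)$ and the empirical measure of $\bar\xi^r$ tends to $\bar\pi_r$.

(a) For $r>1/2$ there is a finite random $C$ with $\bar h_0\geq g_0^r-C$, and this inequality persists. Letting $r\downarrow1/2$ gives $\liminf\bar J_t/t\geq\jm$. Now use \eqref{eq:emp}.

(b) For $1/2<r<\rho<r'$ (with $r'=1$ if $\rho=1$) we obtain in the same way
\[g^{r'}-C\leq\bar h\leq\bar g^r+C.\]
This gives the limit of $\bar J_t/t$. The difference $\bar g^r_t-g^r_t$ is largest at $0$, where it is $o(t)$. Hence also
\begin{equation}\label{eq:flat}
\sup_{x,u\leq t}\big|\bar h_u(x)-j(\rho)u+\rho x\big|=o(t)\quad\text{in }L^1.
\end{equation}

Fix $\varepsilon\in(0,1)$, and view the pair $(\bar\eta,\bar\xi^\rho)$ from a uniform point of $[1,\varepsilon t]\times[0,t]$. Any limit law is translation invariant and stationary. By \eqref{eq:flat} both marginals have mean density $\rho$ and mean current $j(\rho)$, so both equal $\nu_\rho$. By (L2) the limit has no discrepancies.

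The number of discrepancies destroyed at bond $1$ by time $t$ is at most $x$ plus the number that enter $[1,x]$ through bond $x$. Averaging over $x\leq\varepsilon t$ bounds its mean by $\varepsilon t+o(t)$. A discrepancy at site $2$ is destroyed at rate at least one. So limit points of the time-averaged law of the pair have no discrepancy at site $2$. As in Proposition \ref{prop:res}, they then have none at all, and $\bar\cE_t\to\bar\pi_\rho$ follows.
\end{proof}

\section{Stationary measures for a general mechanism}

\subsection{Two coupling estimates}
The next two lemmas replace attractiveness. Their proofs are deferred to Section \ref{sec:details}. The first says that a stationary process of high density stays close to its saturation.

\begin{lm}\label{lm:tight}
Let $\mu$ be an extremal stationary measure. Suppose that $\cJ(\mu)<j(r)$ and $\ud>r$ for some $r\in(0,1/2]$. Then, for the process started from $\mu$, the variables $(D_t)_{t\geq0}$ of \eqref{eq:D} are tight.
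\end{lm}

The second says that a slow boundary is unaffected by distant particles.

\begin{lm}\label{lm:shield}
Fix $u\in(0,1)$, $v<j(u\vee\frac12)$ and $\varepsilon>0$. There is a constant $K$ for which the following holds. Let $X\geq1$ and $M\geq0$. Let $\eta^-\leq\eta$ agree on $[1,X]$, and suppose that
\[n_x(\eta)\leq ux-M\quad\text{for all }x\geq X.\]
Run two processes from $(s,\eta^-)$ and $(s,\eta)$ with common clocks. Outside an event of probability at most $\varepsilon$, if either process satisfies
\begin{equation}\label{eq:slow}
J_t\leq vt+M-K\quad\text{for all }t\geq0,
\end{equation}
then their boundary states always agree, and on every finite set of sites their configurations eventually agree.
\end{lm}

\subsection{Three types of stationary measure}

\begin{prop}\label{prop:types}
Let $\mu$ be an extremal stationary measure, and write $\cJ(\mu)=j(\rho)$ with $\rho\leq1/2$. Then $\mu$ is of one of the following types.
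\begin{itemize}
\item \emph{Low:} $0<\rho<1/2$, the density of $\mu$ is $\rho$, and $\ud\leq\rho$.
\item \emph{Maximal:} $\rho=1/2$, the density of $\mu$ is $1/2$, and $\ud\leq1/2$.
\item \emph{High:} $\rho<1/2$, and $\mu$ can be coupled with $\nu_{1-\rho}$ so that there are almost surely finitely many discrepancies.
\end{itemize}
There is at most one high measure with a given current.
\end{prop}

\begin{proof}
Suppose that $\rho<1/2$ and $\ud\leq\rho$. Limit points of the averaged shifts of $\mu$ have mean density at most $\rho$ and mean current $j(\rho)$, so they equal $\nu_\rho$. If $\rho=0$, the vanishing of the current would give
\[\EE\eta(x+1)-\EE\eta(x)=(1-q)\,\EE[\eta(x+1)(1-\eta(x))]\geq0.\]
Since $\EE\eta(1)>0$ by \eqref{eq:A}, this contradicts $\ud=0$. So $\mu$ is low.

Suppose that $\rho<1/2$ and $\ud>\rho$. Lemma \ref{lm:tight} applies with $r$ slightly larger than $\rho$. A limit point of the time-averaged law of the process and its saturation is thus a stationary coupling with finitely many discrepancies. In it the two integrated currents differ by a tight amount, so the second marginal is $\bar\pi_{1-\rho}$. The same argument applies to $\xi^{1-\rho}$. Gluing the two couplings along $\bar\pi_{1-\rho}$ shows that $\mu$ is high.

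Gluing also couples two high measures of equal current so that, with positive probability, they agree beyond some fixed site $X$. During $[0,1]$ use common clocks at the bonds $x\geq X$ and independent clocks elsewhere. By \eqref{eq:A}, with positive probability bond $X$ does not ring, and both processes end with internal state $s_*$ and with $[1,X]$ full. Using common clocks afterwards, they coincide forever. Their empirical measures then have the same limit, so the two measures are equal.

Finally let $\rho=1/2$. The density is $1/2$ by (L1). The saturation has mean current at least $\jm$, so time averaging gives $\mu\leq\bar\pi_{1/2}\leq\bar\pi_r$ for $r>1/2$. We have just seen that $\bar\pi_r$ differs from $\nu_r$ at finitely many sites. Hence $\ud\leq1/2$.
\end{proof}

The proof also shows that
\begin{equation}\label{eq:satdens}
\ud\leq r\quad\text{$\bar\pi_r$-almost surely, for all }r\in[1/2,1].
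\end{equation}

\begin{prop}\label{prop:attract}
Let $\mu$ be a low measure of density $\rho$. From every initial state with $\ud<1-\rho$, the event $\{\cE_t\to\mu\}$ has positive probability.
\end{prop}

\begin{proof}
We first treat the state $(s_*,\emptyset)$. By \eqref{eq:A} we can pick a state $(s_*,\eta)$ with $\eta(1)=1$ and $\ud<1/2$, from which $\cE_t\to\mu$ almost surely. Take $u=1/2$, $v\in(j(\rho),\jm)$ and $\varepsilon=1/4$ in Lemma \ref{lm:shield}. Choose $M$ so that this process satisfies \eqref{eq:slow} with probability at least $3/4$. Then choose $X$ so that $n_x(\eta)\leq x/2-M$ for $x\geq X$.

Let $\eta^-$ be $\eta$ with all particles beyond $X$ removed. By the lemma, $\cE_t\to\mu$ with probability at least $1/2$ from $(s_*,\eta^-)$. This state can be reached from $(s_*,\emptyset)$: repeatedly bring the boundary to $(s_*,1)$ and move the new particle to its place. Hence
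\[p:=\PP_{(s_*,\emptyset)}(\cE_t\to\mu)>0.\]

Now consider a state with $\ud<u<1-\rho$. Take $v\in(j(\rho),j(u\vee\frac12))$ and $\varepsilon=p/4$. Choose $M>0$ so that, from $(s_*,\emptyset)$, both \eqref{eq:slow} and $\cE_t\to\mu$ hold with probability at least $p/2$.

We claim that, with positive probability, the given state evolves in unit time to some $(s_*,\eta)$ with
\begin{equation}\label{eq:clear}
n_x(\eta)\leq(ux-M)_+\quad\text{for all }x.
\end{equation}
To see this, take $Y$ large and require that bond $Y$ does not ring. Inside $[1,Y]$, bring the boundary to $(s_*,1)$ and move all particles as far right as possible. For $x>Y$, the count $n_x$ grows by at most one plus the number of rings at bond $x$. With positive probability these numbers are small enough for \eqref{eq:clear}, simultaneously for all $x>Y$.

By \eqref{eq:clear}, $\eta$ is empty on $[1,X]$ for $X=\lceil M/u\rceil$. Lemma \ref{lm:shield} with $\eta^-=\emptyset$ now gives $\cE_t\to\mu$ with probability at least $p/4$ from $(s_*,\eta)$.
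\end{proof}

\subsection{Classification and convergence}

\begin{thm}\label{thm:class}
There is at most one low measure. Let $\rho_*$ be its density if it exists, and let $\rho_*=1/2$ otherwise. Then parts \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:1} hold, and part \textup{(iii)} holds for reservoirs. Theorem \ref{thm:2} holds as well, subject in the case $\rho\vee\frac12=1-\rho_*$ to part \textup{(iii)} for the limit of $\cE_t$.
\end{thm}

\begin{proof}
Suppose that $\mu$ is low with density $\rho_*$. By Proposition \ref{prop:attract} and ergodicity, every extremal measure with $\ud<1-\rho_*$ equals $\mu$. All other extremal measures are thus high, with density at least $1-\rho_*$. Together with Proposition \ref{prop:types} this proves (i) and the uniqueness in (ii). These statements also follow directly from that proposition if there is no low measure.

Start from a configuration of density $\rho$, put $r=\rho\vee\frac12$, and run the process together with its saturation. By Proposition \ref{prop:sat}, every sequence of times tending to infinity has a subsequence along which $\bar\cE_t\to\bar\pi_r$ almost surely. For $\rho\leq1/2$ no subsequence is needed. Let $\mu'$ be a limit point of $\cE_t$ along it. By \eqref{eq:emp} and \eqref{eq:satdens}, $\mu'$ is a mixture of extremal measures of density at most $r$. Since $h\leq\bar h$, we also have $\cJ(\mu')\leq j(r)$.

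If $r\leq1-\rho_*$, all components of $\mu'$ have current $j(\rho_*)$, by (i). They all have density $\rho_*$ unless $r=1-\rho_*>1/2$.

If $r>1-\rho_*$, then by (i) every component has current at least $j(r)$, with equality only for density $r$. So almost every component has density $r$.

This proves the existence in (ii), and the assertions of Theorem \ref{thm:2}. For reservoirs, (iii) follows from Proposition \ref{prop:res}.
\end{proof}

\begin{cor}
For a reservoir, $\rho_*=1/2$ if $\alpha-\gamma\geq(1-q)/2$. Otherwise $\rho_*$ is the root of \eqref{eq:bern} in $(0,1/2)$, and $\pi_{\rho_*}=\nu_{\rho_*}$.
\end{cor}

\begin{proof}
In the second case the root exists and gives a low measure. In the first case, lower $\alpha$ to $\gamma+(1-q)/2$. For this reservoir $\nu_{1/2}$ is stationary, and it is the smallest stationary measure by Proposition \ref{prop:res}. By monotonicity in $\alpha$, every stationary measure of the original reservoir dominates $\nu_{1/2}$. So none is low.
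\end{proof}

\section{Uniqueness for half-space TASEP}\label{sec:tasep}

The following result completes the proofs of Theorems \ref{thm:1} and \ref{thm:2}.

\begin{thm}\label{thm:tasep}
Let $q=0$ and let $B$ be irreducible. Then two extremal stationary measures $\mu,\mu'$ with the same current $J$ are equal.
\end{thm}

Two low measures are equal, and so are two high measures of the same current. We may therefore assume that $\mu$ is low or maximal, and that $\mu'$ is high or maximal. In particular $J>0$.

\subsection{Passage times}
Label the particles of a stationary process by $n\in\mathbb Z$, in the order in which they cross bond $1$. Let $G_n(x)$ be the time at which particle $n$ crosses bond $x$. Then
\begin{equation}\label{eq:lpp}
\begin{aligned}
G_n(1)&=G_{n-1}(2)+v_n,\\
G_n(x)&=\max\{G_n(x-1),G_{n-1}(x+1)\}+w_n(x),\qquad x\geq2,
\end{aligned}
\end{equation}
where the $w_n(x)$ are independent exponential variables of mean one.

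The mechanism generates $v_n$ as follows. From its state at time $G_{n-1}(1)$ it evolves by $B$ for the \emph{blocking time} $G_{n-1}(2)-G_{n-1}(1)$, and reaches a state $\sigma_n$. It then evolves by $B$, with exit at rate one from the occupied states, and $v_n$ is the time until the exit. Let $s_n$ be the internal state at that moment.

Let $Z_n$ consist of this piece of boundary trajectory, the time $v_n$, and the differences $(G_n(x)-G_n(1))_{x\geq2}$. Under the Palm measure of the crossing times, $(Z_n)$ is a stationary ergodic Markov chain, whose law determines $\mu$ by Palm inversion \cite{BB03}. Moreover $G_n(2)/n\to1/J$ almost surely and in $L^1$. We realize the chains $G,G'$ of $\mu,\mu'$ with the same weights $w$, and conditionally independent given $w$.

We call $(G_n(x))_{x\geq2}$ a \emph{row}. For two rows write $F\preceq F'$ if $F-F'$ is nonincreasing in $x$. For two arrays obeying \eqref{eq:lpp}, the difference at $(n,x)$ lies between the differences at $(n,x-1)$ and $(n-1,x+1)$. By induction on $x$, the order $\preceq$ is preserved whenever the first array has the larger $v_n$. The choice $v\equiv0$ gives the saturated process, shifted by one site.

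We also need the following observation, valid for finitely many arrays at once, each driven by an independent copy of the mechanism or by $v\equiv0$.
\begin{enumerate}
\item[($*$)] Fix $X\geq2$. Given the rows up to $n$, with positive probability row $n+X-2$ is determined by $(G_n(x))_{x\geq X}$ and $w$, and
\[G_{n+X-2}(2)=G_n(X)+\sum_{i=1}^{X-2}w_{n+i}(X-i).\]
\end{enumerate}
Indeed, it suffices that $v_{n+1},\dots,v_{n+X-2}$ and the weights $w_{n+i}(x)$ with $i\geq1$, $i+x<X$, have sum less than $G_n(X)-G_n(X-1)$.

\begin{lm}\label{lm:dom}
There is an array $\bar G$ obeying \eqref{eq:lpp} with $v\equiv0$, whose increments are a stationary function of the past of $G'$, such that $G_n\preceq\bar G_n$, $G_n'\preceq\bar G_n$, and $\bar G_n(2)/n\to1/J$ almost surely.
\end{lm}

\begin{proof}
Start from the row $G'_{-k}$ and use $v\equiv0$. The increments in $x$ increase with $k$. Let $\bar G$ be the limit, defined up to an additive constant. Call $\EE[\bar G_1(2)-\bar G_0(2)]$ its \emph{growth rate}. By monotone convergence it is the long-run mean growth per step of the array started from $G_0'$. This array is bounded above by $G'$, so Proposition \ref{prop:sat} and uniform integrability show that the rate is $1/J$. All increments are finite, because $\bar G_n(x)\leq\bar G_{n+x-2}(2)$. The almost sure limit follows from the ergodicity of $G'$.

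The same construction from $G$ gives an array $\hat G\succeq G$ with growth rate $4$, by Proposition \ref{prop:sat}(a). Starting from a constant row instead gives an array $\check G$ with $\check G\preceq\hat G$ and $\check G\preceq\bar G$. Its growth rate is also $4$.

When $v\equiv0$, the growth rate is one plus the mean increment from $x=2$ to $x=3$. So these increments agree for $\check G$ and $\hat G$, and $\check G_n(2)-\hat G_n(2)$ does not depend on $n$. By ($*$), $\check G_n(X)-\hat G_n(X)$ equals the same constant for every $X$. Hence $G\preceq\hat G\preceq\bar G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tasep}}
Put
\[\Delta_n=G_n-\bar G_n,\qquad d_n=\Delta_n(2),\qquad b_n=\inf_{k\leq n}d_k,\]
and define $\Delta',d',b'$ from $G'$ in the same way. Each $\Delta_n$ is nonincreasing in $x$, and $d_n=o(n)$. Consider the invariant event
\[\mathcal I=\{\Delta_n(x)>b_n\text{ for all }n\text{ and all }x\geq2\},\]
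and its analogue $\mathcal I'$.

\smallskip
\textbf{(i)} \emph{Suppose that $\PP(\mathcal I)=\PP(\mathcal I')=0$.} Then $b_n$ is finite and $d_n-b_n$ is stationary, so $b_n/n\to0$ in probability. The increments of $b$ are stationary and nonpositive, so $b_n=b$ is constant in $n$. By ($*$), $\Delta_n(x)\geq b$ for all $n$ and $x$. Consequently some $\Delta_n$ equals $b$ for all large $x$.

This property passes to the next row. To see this, note that $G_{n+1}(x-1)\leq G_n(x+1)$ for infinitely many $x$. Otherwise the difference would eventually stay positive, while its increments are bounded above by $w_{n+1}(x)-w_n(x+2)$, the steps of a symmetric random walk. At each large $x$ of this kind we have $\Delta_{n+1}(x)\leq\Delta_n(x+1)=b$.

The same applies to $G'$. So for some $n$ and $X$, with positive probability $G_n-G_n'$ is constant on $[X,\infty)$. By ($*$), two later rows differ by a constant with positive probability. By irreducibility, the next states $\sigma,\sigma'$ then agree with positive probability. From that point the two chains can be run identically, and ergodicity gives $\mu=\mu'$.

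\smallskip
\textbf{(ii)} \emph{Suppose that $\PP(\mathcal I)>0$.} The argument for $\mathcal I'$ is the same, with the roles exchanged. We keep $G$, $\bar G$ and $w$, and resample $G'_n$ for $n\geq1$. The relation $G'_n\preceq\bar G_n$ persists.

By irreducibility there is $c>0$ such that the mechanism passes from any state to any other in unit time, without an exit, with probability at least $c$. Toss independent coins with success probability $c$, and perform step $n$ as follows.
\begin{itemize}
\item If $s_{n-1}=s'_{n-1}$ and the blocking times agree, the second mechanism copies the first.
\item Otherwise $\sigma_n'$ is sampled independently. If coin $n$ succeeds, the second mechanism passes from $\sigma_n'$ to $\sigma_n$ in unit time, without exit, and then copies the first. If the coin fails, it is sampled from the residual law.
\end{itemize}
The chain $G'$ has the correct law. Success of coin $n$ implies $s_n'=s_n$ and $v_n'\geq v_n$.

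Fix $K\geq2$ and $N$. Call $m<N$ a \emph{record} if
\[d_{m-1}<\min\{d_m,\dots,d_N,\Delta_N(K)\}.\]
We claim that if $m\geq1$ is a record and coin $m$ succeeds, then $Z_N$ and $Z_N'$ agree up to site $K$.

Put $a=G_m'(1)-G_m(1)$, so that $a\geq d'_{m-1}-d_{m-1}$. Expanding \eqref{eq:lpp} for $n\geq m$ gives $G_n(x)=\max\{O_n(x),P_n(x)\}$. Here $O$ is the contribution of paths from row $m-1$ that use only the weights $w$, and $P$ is the contribution of paths from $G_m(1),\dots,G_n(1)$. Decompose $G'$ in the same way. Since $\Delta_{m-1}$ and $\Delta'_{m-1}$ are nonincreasing,
\[O_n\leq\bar G_n+d_{m-1},\qquad O_n'\leq\bar G_n+d'_{m-1}\leq\bar G_n+d_{m-1}+a.\]
Assume inductively that $G_k'(1)=G_k(1)+a$ and $s_k'=s_k$ for $m\leq k\leq n$. Then $P_n'=P_n+a$. Wherever $\Delta_n(x)>d_{m-1}$, we have $G_n(x)=P_n(x)$ and $P_n'(x)>O_n'(x)$, so $G_n'(x)=G_n(x)+a$. For $n\leq N$ this applies at $x=2$. The blocking times thus agree, and step $n+1$ is copied, which continues the induction. For $n=N$ it applies to all $x\leq K$, and the claim follows.

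On $\mathcal I$ the infimum $b_N$ is not attained, and it is smaller than $\Delta_N(K)$. So there are infinitely many records $m<N$. By stationarity, the number of records in $[1,N)$ tends to infinity in probability on $\mathcal I$ as $N\to\infty$. The coins are independent of $(G,\bar G)$, and therefore
\[\PP(\mathcal I,\ Z_N\text{ and }Z_N'\text{ do not agree up to site }K)\to0.\]
Both chains are ergodic. Comparing their time averages on $\mathcal I$ shows that $Z_0$ and $Z_0'$ have the same law, so $\mu=\mu'$.\qed

\section{The ASEP on a segment}\label{sec:segment}

\begin{proof}[Proof of Theorem \ref{thm:3}]
It suffices to treat extremal stationary measures. Pass to a subsequence along which their currents $\cJ_L$ converge to a limit $J$, and the laws seen from the two ends converge to $\mu$ and $\mu'$. At the right end we reflect space and exchange particles with holes. Then $\mu$ and $\mu'$ are stationary in half-space for $B$ and $B'$. Theorem \ref{thm:1}(i) gives
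\[J\leq\min\{j(\rho_*),j(\rho_*')\}.\]

Call $r\in(0,1)$ \emph{generic} if the extremal components of $\mu$ of density $r$, and those of $\mu'$ of density $1-r$, have weight zero. This excludes only countably many values. Fix a generic $r$ with $j(r)>J$. Let $\xi^r$ now denote the stationary $\nu_r$ process on the segment, with reservoirs matched to $r$ at both ends. Take a stationary coupling with it, defined for all real times, and put
\[Y_t=h_t-g^r_t,\qquad m_t=\inf\{Y_u(x):u\leq t,\ 0\leq x\leq L\}.\]
For large $L$ the process $Y$ has negative drift, so $m_t$ is finite. Bulk rings preserve the inequality $Y\geq m$. Thus $m$ decreases only through moves at the two ends, at mean rates $\lambda_L$ and $\lambda_L'$ which satisfy
\begin{equation}\label{eq:rates}
\lambda_L+\lambda_L'=j(r)-\cJ_L.
\end{equation}

We claim that $\lambda_L\to0$ if $j(r)<j(\rho_*)$. We have $\lambda_L\leq C\,\PP(Y_0(0)=m_0)$. On this event, for each $n\leq L$,
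\[h_0(0)-h_0(n)\leq g^r_0(0)-g^r_0(n),\qquad h_0(0)-h_{-n}(0)\leq g_0^r(0)-g^r_{-n}(0).\]
Let $L\to\infty$ and then $n\to\infty$. The limiting probability is at most the weight of those components of $\mu$ whose density $\rho$ satisfies $\rho\leq r$ and $j(\rho)\leq j(r)$. By Theorem \ref{thm:1}(i) these conditions force $\rho=r$, so the weight is zero. By symmetry, $\lambda_L'\to0$ if $j(r)<j(\rho_*')$.

If $J$ were smaller than $\min\{j(\rho_*),j(\rho_*')\}$, a generic $r$ with $j(r)$ strictly between them would contradict \eqref{eq:rates}. This proves the first assertion.

Any limit $\Lambda$ of the law seen from a uniform site falls under (L1) and has mean current $J$. If $J=\jm$, then $\Lambda=\nu_{1/2}$. By symmetry it remains to treat $\rho_*<\rho_*'$.

Take a generic $r\in(\rho_*,\rho_*')$. Then $\lambda_L'\to0$, so $\lambda_L\to\kappa:=j(r)-j(\rho_*)>0$. Put
\[U=Y_0(0)-m_0,\qquad V_n=\max_{0\leq u\leq n}\big(Y_0(0)-Y_u(0)\big).\]
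The left end lowers $m$ at most $(V_n-U)_+$ times during $[0,n]$. Therefore
\[\lambda_L\leq\EE[V_n/n;\ U\leq V_n].\]
Almost all components of $\mu$ have current $j(\rho_*)$, since this is both their mean and their upper bound. Hence $V_n/n\to\kappa$ in $L^1$, as $L\to\infty$ and then $n\to\infty$. It follows that $U$ is tight in $L$.

Finally $n_L(\eta_0)-n_L(\xi_0^r)=Y_0(0)-Y_0(L)\leq U$, so $\Lambda$ has mean density at most $r$. Letting $r\downarrow\rho_*$, it has mean density at most $\rho_*$ and mean current $j(\rho_*)$. Thus $\Lambda=\nu_{\rho_*}$.
\end{proof}

\section{Details of the coupling estimates}\label{sec:details}

\subsection{Marked discrepancies}
Let $h^-$ be driven by a mechanism, and let $h^+$ be saturated. Assume that $\eta^-\leq\eta^+$, with initial data independent of the clocks. Put $\Delta=h^+-h^-$, and give the discrepancy at site $x$ the label $\Delta(x-1)$. Labels travel with the discrepancies and increase towards the boundary. A discrepancy at site $1$ has label $\Delta(0)$.

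Fix $c\in\mathbb Z$, and at time zero \emph{mark} all integers $i\leq c$. Suppose that labels $i+1$ and $i$ occupy neighbouring sites and that exactly one of them is marked. A ring of rate $1$ at the bond between them then places the mark on $i$, and a ring of rate $q$ places it on $i+1$. Marks make no other moves.

Let $R^c_t(k)$ be the number of marked integers greater than $k$, and put
\[e^c_t(k)=R_t^c(k)-(c-k)_+\geq0,\qquad A^c_t=\sum_ke_t^c(k).\]
Define
\begin{equation}\label{eq:mix}
\begin{aligned}
h^c_t(x)&=h_t^-(x)+c-R^c_t(\Delta_t(x))\\
&=\min\{h_t^-(x)+c,\ h_t^+(x)\}-e^c_t(\Delta_t(x)).
\end{aligned}
\end{equation}
The particles of $h^c$ are those of $\eta^-$ together with the marked discrepancies. They move according to the bulk clocks, and a ring at bond $x$ changes $h^c$ only at $x$. So $h^c$ is a solution.

\begin{lm}\label{lm:block}
Let $\theta=(1+q)/2$. There is $C=C(q)$ such that, for all $c$, $t$ and $n\geq1$,
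\[\PP\Big(\sup_{t\leq u\leq t+1}A^c_u\geq n\ \Big|\ h^-,h^+\Big)\leq C\theta^n.\]
Consequently $E_t(x):=\sup_c e_t^c(\Delta_t(x))$ satisfies $\PP(E_t(x)\geq n)\leq C'\theta^n$.
\end{lm}

\begin{proof}
Rings between two discrepancies affect neither $h^-$ nor $h^+$. Given these two trajectories, such rings are still Poisson. The marks then perform an ASEP whose bonds are open at prescribed times.

Mark configurations correspond to Young diagrams, with profile $e^c$ and area $A^c$. The probability measure proportional to $q^{\mathrm{area}}$ is reversible for each bond separately. Started from this measure, the process is stationary, and by monotonicity it contains our diagram at all times. The number of diagrams of area $n$ grows subexponentially, and the area increases from $n-1$ to $n$ at rate at most $n$. This proves the first bound.

If $e^c(k)\geq n$, then $e^c\geq n$ at all integers between $k$ and $c$, so $A^c\geq n+|k-c|$. Summing the first bound over $c$ gives the second.
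\end{proof}

The supremum over $c$ allows us to choose $c$ in terms of another process driven by the same clocks.

\subsection{Proof of Lemma \ref{lm:tight}}
Let $h$ be the stationary process with $h_0(0)=0$, and let $h^+=\bar h$ be its saturation. Let $h^-$ start from $h^-_0\equiv0$ and use the reservoir clocks of $\xi^r$. Then $\eta^-\leq\bar\eta$ and $\eta^-\leq\xi^r$. The second inequality implies that the time increments of $h^-(0)$ are at least those of $g^r(0)$.

Fix $t$, and choose
\[c=\min_{0\leq u\leq t}\big(h_u(0)-h^-_u(0)\big)\leq0.\]
By \eqref{eq:mix}, $h_0^c\leq h_0$ and $h^c_u(0)\leq h_u(0)$ for $u\leq t$. Hence (C2) gives
\begin{equation}\label{eq:lower}
h_t(x)\geq\min\{h_t^-(x)+c,\ \bar h_t(x)\}-E_t(x).
\end{equation}
Moreover
\begin{equation}\label{eq:lower2}
h^-_t(x)+c\geq h_t(0)-W_t-n_x(\xi_t^r),
\end{equation}
where
\[W_t=\max_{0\leq u\leq t}\big[(h_t(0)-h_u(0))-(g_t^r(0)-g_u^r(0))\big].\]
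Since $\cJ(\mu)<j(r)$, the family $(W_t)$ is tight. This follows by applying the ergodic theorem backwards in time to each of the two stationary processes.

Choose $\varepsilon\in(0,1)$ with $\ud>r+3\varepsilon$, and fix $\delta>0$. By Lemma \ref{lm:block} and the stationarity of $\eta$ and $\xi^r$, we can choose $X_0$ and then $X_1$, independently of $t$, so that the following hold with probability at least $1-\delta$:
\begin{itemize}
\item $W_t\leq\varepsilon X_0$;
\item $n_x(\xi_t^r)\leq(r+\varepsilon)x$ and $E_t(x)<\varepsilon x$ for all $x\geq X_0$;
\item $n_X(\eta_t)\geq(r+3\varepsilon)X$ for some $X\in[X_0,X_1]$.
\end{itemize}
On this event \eqref{eq:lower2} yields
\[h_t^-(X)+c-E_t(X)>h_t(0)-(r+3\varepsilon)X\geq h_t(X).\]
So the minimum in \eqref{eq:lower} at $X$ is the second term, and $\bar h_t(X)-h_t(X)\leq E_t(X)\leq X$. Therefore $D_t\leq2X_1$.\qed

\subsection{Proof of Lemma \ref{lm:shield}}
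Let $h^-$ and $h$ be the two processes, with $h_0^-(0)=h_0(0)=0$. Let $h^+$ be the saturated solution which starts full on $[1,X]$ and has $h_0^+(x)=h_0(x)$ for $x\geq X$. Then $\Delta_0(X)=0$. With $c=0$, the marked discrepancies are initially the particles of $\eta-\eta^-$.

Choose $r\in(u,1)$ and $\delta>0$ with $j(r)>v+2\delta$. By the laws of large numbers for $\xi^r$ and Lemma \ref{lm:block}, there is $K=K(q,u,v,\varepsilon)$ such that, with probability at least $1-\varepsilon$, for all $x$ and $t$,
\[g^r_0(x)\leq-ux+\tfrac K3,\qquad g^r_t(0)\geq(v+2\delta)t-\tfrac K3,\qquad A^0_t<\tfrac K3+\delta t.\]
We work on this event. For $x\geq X$ we have $h_0^+(x)\geq g_0^r(x)+M-K/3$. The inequality extends to $x<X$, because $h_0^+$ has slope $-1$ there. It persists since $h^+$ is saturated, and so
\begin{equation}\label{eq:buffer}
\Delta_t(0)\geq(v+2\delta)t+M-\tfrac{2K}3-h^-_t(0).
\end{equation}

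Let $\tau$ be the first time at which a marked discrepancy occupies site $1$. Before $\tau$ the two mechanisms see the same boundary state and make the same transitions. Thus $h$ coincides with the solution $h^0$ of \eqref{eq:mix}, and $h_t(0)=h_t^-(0)$, for $t\leq\tau$.

Suppose that either process satisfies \eqref{eq:slow}. Then \eqref{eq:buffer} gives $\Delta_t(0)\geq K/3+2\delta t$ for $t\leq\tau$. Every marked label is at most $A_t^0$, which is less than $K/3+\delta t$. Hence the label $\Delta_t(0)$ is never marked, and $\tau=\infty$.

Finally, the discrepancies in $[1,n]$ have labels greater than $\Delta_t(0)-n$. None of them is marked once $\delta t\geq n$, and from then on the two processes agree on $[1,n]$.\qed

\begin{thebibliography}{dGMRW25}

\bibitem[Bah12]{Bah12} C.~Bahadoran. Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries. \emph{Commun. Math. Phys.}, 310:1--24, 2012.

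\bibitem[BB03]{BB03} F.~Baccelli and P.~Br\'emaud. \emph{Elements of Queueing Theory}. Springer, 2nd edition, 2003.

\bibitem[BBCW18]{BBCW18} G.~Barraquand, A.~Borodin, I.~Corwin, and M.~Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open ASEP. \emph{Duke Math. J.}, 167(13), 2018.

\bibitem[BS09]{BS09} M.~Bal\'azs and T.~Sepp\"al\"ainen. Fluctuation bounds for the asymmetric simple exclusion process. \emph{ALEA}, 6:1--24, 2009.

\bibitem[BT26]{BT26} A.~Bufetov and Y.~Tian. Stationary measures and boundary correlations for multispecies half-line ASEP, 2026. arXiv:2610.34530.

\bibitem[DEHP93]{DEHP93} B.~Derrida, M.~R. Evans, V.~Hakim, and V.~Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A}, 26:1493--1517, 1993.

\bibitem[dGMRW25]{dGMRW25} J.~de~Gier, W.~Mead, D.~Remenik, and M.~Wheeler. Pfaffian transition probability and correlation kernel of TASEP in half-space. arXiv preprint, December 2025.

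\bibitem[DSY26]{DSY26} S.~Das, E.~Sorensen, and Z.~Yang. Invariant measures for half-space geometric LPP: classification and the one force--one solution principle, 2026. arXiv:2605.22787.

\bibitem[DZ26]{DZ26} D.~Dauvergne and L.~Zhang. The directed landscape in half-space, 2026. arXiv:2604.10020.

\bibitem[EFGM95]{EFGM95} M.~R. Evans, D.~P. Foster, C.~Godr\`eche, and D.~Mukamel. Spontaneous symmetry breaking in a one dimensional driven diffusive system. \emph{Phys. Rev. Lett.}, 74:208--211, 1995.

\bibitem[FKS91]{FKS91} P.~A. Ferrari, C.~Kipnis, and E.~Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.}, 19:226--244, 1991.

\bibitem[Gro04]{Gro04} S.~Gro\ss kinsky. \emph{Phase transitions in nonequilibrium stochastic particle systems with local conservation laws}. PhD thesis, TU M\"unchen, 2004.

\bibitem[He24]{He24} J.~He. Boundary current fluctuations for the half-space ASEP and six-vertex model. \emph{Proc. Lond. Math. Soc.}, 128(2):e12585, 2024.

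\bibitem[HKPS01]{HKPS01} J.~S. Hager, J.~Krug, V.~Popkov, and G.~M. Sch\"utz. Minimal current phase and universal boundary layers in driven diffusive systems. \emph{Phys. Rev. E}, 63:056110, 2001.

\bibitem[Kru91]{Kru91} J.~Krug. Boundary-induced phase transitions in driven diffusive systems. \emph{Phys. Rev. Lett.}, 67:1882--1885, 1991.

\bibitem[Lig75]{Lig75} T.~M. Liggett. Ergodic theorems for the asymmetric simple exclusion process. \emph{Trans. Amer. Math. Soc.}, 213:237--261, 1975.

\bibitem[Lig76]{Lig76} T.~M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.}, 4:339--356, 1976.

\bibitem[Lig85]{Lig85} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem[Loy62]{Loy62} R.~M. Loynes. The stability of a queue with non-independent inter-arrival and service times. \emph{Proc. Cambridge Philos. Soc.}, 58:497--520, 1962.

\bibitem[PS99]{PS99} V.~Popkov and G.~M. Sch\"utz. Steady-state selection in driven diffusive systems with open boundaries. \emph{Europhys. Lett.}, 48:257--263, 1999.

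\bibitem[SD93]{SD93} G.~Sch\"utz and E.~Domany. Phase transitions in an exactly soluble one-dimensional exclusion process. \emph{J. Stat. Phys.}, 72:277--296, 1993.

\bibitem[Son09]{Son09} N.~Sonigo. Semi-infinite TASEP with a complex boundary mechanism. \emph{J. Stat. Phys.}, 136:1069--1094, 2009.

\bibitem[Yan25]{Yan25} K.~Yang. KPZ equation from open ASEP with general boundary asymmetry, 2025. arXiv:2507.11537.

\bibitem[Zha24]{Zha24} X.~Zhang. TASEP in half-space, 2024. arXiv:2409.09974.

\end{thebibliography}
\end{document}
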